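# When can random triangle-free graphs be sandwiched?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare three random triangle-free graphs: the uniform graph with a given number of edges, the uniform regular graph, and the graph built by the triangle-free process. We show that each can be embedded, asymptotically almost surely, in any of the three with slightly more edges. This holds for all average degrees from $\omega(\log n)$ up to the phase transition at $b_*\sqrt n$, and the constant $b_*$ cannot be increased. The case of degree $o(\sqrt n)$ proves a conjecture of DeCamillis and Gao.

## 1 Introduction

A basic way to understand a random graph with dependent edges is to compare it with a simpler one. For random graphs $G,G'$ on $[n]$, let $\sigma(G,G')$ be the maximum of $\mathbb P[G\subseteq G']$ over all couplings, and write $G\preceq G'$ if $\sigma(G,G')\to1$. Every increasing property that holds asymptotically almost surely (a.a.s.) for $G$ then holds a.a.s. for $G'$. Kim and Vu [13] conjectured that the random regular graph satisfies
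$$G_{n,(1-\varepsilon)p}\preceq G_{n,d}\preceq G_{n,(1+\varepsilon)p}\qquad\text{for } d=pn\gg\log n .$$
After the advances in [6, 8], this was proved by Behague, Il'kovič and Montgomery [1].

When triangles are forbidden, there are three natural models:

- $T_{n,m}$, a uniformly random triangle-free graph with $m$ edges;
- $T_{n,d}$, a uniformly random $d$-regular triangle-free graph, where $dn$ is even;
- $P_{n,m}$, the graph after $m$ steps of the triangle-free process, which repeatedly adds a uniformly random pair that creates no triangle, for as long as one exists.

The last is built one random edge at a time and is understood in great detail [2, 3, 7]. The first two are conditioned on very rare events.

**Question 1.1.** When can each of these models be sandwiched between two copies of another?

### 1.1 The irregular setting

Even $T_{n,m}\preceq T_{n,(1+\varepsilon)m}$ is not automatic, because a random subgraph of $T_{n,m}$ is not uniform. Moreover, the structure of $T_{n,m}$ changes with $m$. It is a.a.s. nearly bipartite for $m\gg n^{3/2}$ [16], and bipartite above a threshold of order $n^{3/2}\sqrt{\log n}$ [19]. Jenssen, Perkins, Potukuchi and Simkin [10] showed that there is a phase transition at edge density of order $n^{-1/2}$.

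The probability of triangle-freeness at this density is now known to exponential order [11, 15]. A *kernel* is a symmetric measurable function $W:[0,1]^2\to[0,\infty)$ with integral $1$. Put
$$\operatorname{Ent}(W)=\int(W\log W-W+1),\qquad t_\triangle(W)=\int W(x,y)W(y,z)W(z,x),$$
and $\Phi_b(W)=\operatorname{Ent}(W)+\frac{b^2}3t_\triangle(W)$.

**Theorem 1.2** (Kwan and Pham [15, Corollary 1.2]). *If $2m/n^{3/2}\to b\in(0,\infty)$, then*
$$\log\mathbb P[G_{n,m}\text{ is triangle-free}]=-\Big(\inf_W\Phi_b(W)+o(1)\Big)m,$$
*where the infimum is over kernels.*

The constant kernel is optimal exactly when $b\le b_*$, where
$$b_*^2=\inf\left\{\frac{3\operatorname{Ent}(W)}{1-t_\triangle(W)}:\ W\text{ a kernel},\ t_\triangle(W)<1\right\}.$$

We have $1.15\le b_*\le1.42$. For the upper bound, take two equal blocks with $W=0.05$ inside them and $W=1.95$ between them. For the lower bound, the computer-assisted result [15, Theorem 1.6 and the discussion after it] shows that for $c\le4.34$, a constant minimizes $\Phi_c$ among symmetric functions with values in $[0,1]$. If $c=be^{b^2}$, this constant is $s=e^{-b^2}$. Comparing it with $\min\{sW,1\}$ gives $\Phi_b(W)\ge\Phi_b(1)$ for every kernel $W$, and $b=1.15$ gives $c<4.34$.

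### 1.2 The regular setting

DeCamillis and Gao [5] proved that, for even $n$, the graph $T_{n,d}$ becomes bipartite at $d=\frac{\sqrt3}2\sqrt{n\log n}$, as $T_{n,m}$ does. Seeking a general transfer principle, they conjectured that $T_{n,d}$ can be sandwiched between two graphs $T_{n,m}$ with $m\sim dn/2$ whenever $\log n\ll d\ll\sqrt n$. They also asked what happens for larger $d$. The Kim–Vu coupling does not answer this, since triangle-freeness is too unlikely to condition on.

### 1.3 Our contribution

We answer Question 1.1 at all densities from $d\gg\log n$ up to the phase transition.

**Theorem 1.3.** *Fix $\varepsilon>0$. Let each of $G,G'$ be any one of the three models, with average degrees $d\gg\log n$ and $d'\ge(1+\varepsilon)d$.*

- *(1-statement) If $d'\le(b_*-\varepsilon)\sqrt n$, then $\sigma(G,G')\to1$.*
- *(0-statement) Suppose that $G'=T_{n,m'}$, that $d'/\sqrt n\to b\in(b_*,\infty)$, and that $d\ge(1-\frac1{5b^2})d'$. If $G$ is the process, or if $d\le(b_*-\varepsilon)\sqrt n$, then $\sigma(G,G')\to0$.*

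In particular, $T_{n,m}$ is asymptotically monotone in $m$ up to the transition, but not across it. Letting the gap between $d$ and $d'$ shrink slowly and gluing two couplings proves the conjecture of [5], in a larger range.

**Corollary 1.4.** *If $\log n\ll d\le(b_*-\varepsilon)\sqrt n$, then there are $m_*,m^*=(1+o(1))dn/2$ and a coupling in which a.a.s. $T_{n,m_*}\subseteq T_{n,d}\subseteq T_{n,m^*}$. The same holds with copies of $P_{n,m_*}$ and $P_{n,m^*}$ as the outer graphs.*

Our proof also shows that, in the sparse regime, forbidding triangles does not move the threshold for containing any triangle-free structure, spanning or not. Let $\langle\mathcal F\rangle$ be the set of graphs that contain a member of $\mathcal F$.

**Corollary 1.5.** *Let $G$ be any of the three models, with $\log n\ll d\ll\sqrt n$ and $p=d/n$. For fixed $\varepsilon\in(0,1)$ and any family $\mathcal F$ of triangle-free graphs on $[n]$,*
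$$\mathbb P[G_{n,(1-\varepsilon)p}\in\langle\mathcal F\rangle]-o(1)\le\mathbb P[G\in\langle\mathcal F\rangle]\le\mathbb P[G_{n,(1+\varepsilon)p}\in\langle\mathcal F\rangle]+o(1).$$

Finally, we obtain joint edge probabilities, which were also asked for in [5].

**Corollary 1.6.** *If $\log n\ll d\le(b_*-\varepsilon)\sqrt n$ and $F$ is a triangle-free graph on $[n]$ with $O(1)$ edges, then $\mathbb P[F\subseteq T_{n,d}]\sim(d/n)^{|F|}$.*

### 1.4 Other related results

Jenssen, Perkins and Potukuchi [9] compare the defect edges of a dense triangle-free graph with two conditioned binomial graphs by a sequential coupling. We know of no earlier sandwich between two different models on our list.

Several of our tools are adapted from earlier work. Exposing edges in random order and estimating their probabilities by switchings [18] follows [1, 6, 8]. As in [1], we use the fact that very likely properties stay likely under conditioning. Section 6.1 adapts McDiarmid's replacement argument [17], and Section 6.2 uses a Markov chain on graphs with a degree defect, in the spirit of [12]. Section 8.1 is a bounded-time version of Bohman's analysis [2]. Our counts of independent sets are in the style of [14].

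### 1.5 Open questions

We do not determine the numerical value of $b_*$. We also leave open whether $T_{n,d}$ can be sandwiched between two graphs $T_{n,m}$ when all three are supercritical and $d=\Theta(\sqrt n)$. It is natural to ask whether Theorem 1.3 extends to every strictly 2-balanced forbidden graph.

## 2 Preliminaries

We identify graphs with their edge sets and ignore rounding where it is harmless. For a model with $m$ edges, put $d=2m/n$ and $p=d/n$. Always $d\gg\log n$. Passing to subsequences, we assume that $d/\sqrt n\to b\in[0,\infty)$, and we put $\kappa=e^{-b^2}$. Implicit constants may depend on $b$. Let $\mathcal T_{n,m}$ and $\mathcal T_{n,d}$ be the supports of the uniform models, and let $\nu$ be the number of all graphs on $[n]$ with $m$ edges.

An event holds *with very high probability* (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. An estimate that holds w.v.h.p. for each fixed error also holds w.v.h.p. for some error tending to zero.

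Let $e(A,B)$ count the ordered adjacent pairs in $A\times B$. A graph on $V\subseteq[n]$ is *quasirandom* if $e(A,B)=p|A||B|+o(m)$ uniformly over $A,B\subseteq V$. A pair of distinct vertices is *open* if they are non-adjacent and have no common neighbour. Let $O(u)$ be the set of $w$ such that $uw$ is open, and let $N[u]=N(u)\cup\{u\}$.

Strassen's theorem [21] states that
$$1-\sigma(G,G')=\max_{\mathcal U}\big(\mathbb P[G\in\mathcal U]-\mathbb P[G'\in\mathcal U]\big),\tag{1}$$
where $\mathcal U$ ranges over increasing families.

We give each edge $e$ a label $U_e\in[0,1]$. In the uniform models the labels are independent and uniform. In the process, they are the order statistics of $m$ such variables, assigned in order of arrival. Let $\rho$ be the density of the labelled graph, and let $N_I(v)$ be the set of neighbours joined to $v$ by an edge with label in $I$.

**Definition 2.1.** A model is *tame* if w.v.h.p. it lies in a set of labelled $m$-edge graphs $G$, called *typical*, that satisfy the following uniformly over $u\ne v$ and intervals $I\subseteq[0,1]$.

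- (T1) $|N_I(v)|=|I|d+o(d)$.
- (T2) $|N(u)\cap N(v)|=o(d)$.
- (T3) $|O(u)|=\kappa n+o(n)$.
- (T4) $|N_I(v)\cap O(u)|=\kappa|I|d+o(d)$ if $uv\notin G$.
- (T5) $\rho(G^*)=(1+o(1))\rho(G)$ whenever $G^*$ is triangle-free, has the same degrees as $G$, and arises from $G$ by replacing two labelled edges.

The next lemma is a structural form of the upper bound in Theorem 1.2. Structural results of this kind also appear in [11]; we prove the form we need in Section 7. We regard functions on $[n]^2$ as step functions on $[0,1]^2$.

**Lemma 2.2.** *Let $b>0$, fix $\varepsilon>0$, and let $n$ be large. To all but at most $\nu e^{-b^2m}$ graphs $G\in\mathcal T_{n,m}$ one can assign a kernel $W_G$ on $[n]^2$ with the following properties.*

*(a) $|e(A,B)-p\sum_{A\times B}W_G|\le\varepsilon m$ for all $A,B$.*

*(b) If $a\le1$ and $e(A,B)\ge ap|A||B|-o(m)$ for all $A,B$, then $W_G\ge a-\varepsilon$.*

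*(c) For $x\le b^2$, at most $\nu e^{-(x-\varepsilon)m}$ graphs have $\Phi_b(W_G)\ge x$.*

The following lemma is proved in Section 8. Its proof is the only place where the condition $b<b_*$ is used.

**Lemma 2.3.** *The model $P_{n,m}$ is tame for every $b$, and $T_{n,m}$ and $T_{n,d}$ are tame for $b<b_*$. In these ranges, if $b>0$, the models are also quasirandom w.v.h.p.*

## 3 Proof of the 0-statement of Theorem 1.3

In this section $b,m,p$ are the parameters of $G'$.

**Claim 3.1.** *Let $\gamma=3/(14b^2)$. Every bounded kernel $W\ge1-\gamma$ has $\Phi_b(W)\ge b^2/3$.*

*Proof.* Write $W-1=U=U_+-U_-$, and let $g,g_+,g_-$ be the integrals of $U,U_+,U_-$ over one variable. Since $U_-\le\gamma\le1/2$ and $g_+^2\le2g^2+2g_-^2$,
$$t_\triangle(W)=1+3\int g^2+t_\triangle(U)\ge1+3\int g^2-3\gamma\int g_+^2-\gamma\int g_-^2\ge1-7\gamma\int U_-^2 .$$
The claim follows because $\operatorname{Ent}(W)\ge\frac12\int U_-^2$. ◇

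By Lemma 2.3, a.a.s. every graph containing $G$ satisfies the hypothesis of Lemma 2.2(b) with $a=1-1/(5b^2)>1-\gamma$. By Claim 3.1 and Lemma 2.2(c), at most $\nu e^{-(b^2/3-o(1))m}$ members of $\mathcal T_{n,m}$ satisfy that hypothesis. Since $b>b_*$, Theorem 1.2 gives $|\mathcal T_{n,m}|\ge\nu e^{-(b^2/3-c)m}$ for some $c>0$. Hence $\mathbb P[G\subseteq G']\to0$ in every coupling. □

## 4 Proof of the 1-statement of Theorem 1.3

### 4.1 The obstacle and the new ideas

The usual sandwich coupling grows two graphs together and lets the larger one accept extra edges. Here this fails, because an extra edge closes pairs that the smaller graph will need later.

We therefore keep the exposed parts of $G$ and $G'$ identical. We search the labels of $G'$ at a different speed for each pair, chosen so that edges are found at exactly the rate that $G$ requires. The speeds stay nearly equal, and this embeds all but a small fraction of $G$.

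We embed the remaining edges in a sparse binomial graph. We then show that, for the purpose of containing a triangle-free graph, the unexposed part of $G'$ is at least as good as this binomial graph.

### 4.2 Exposing most of the edges

A *history* is an event $\mathcal E$ of positive probability that is specified by an *exposed graph* $H$, an interval $K_e$ for each $e\in H$, and a *threshold* $\theta_e$ for each pair $e$ open in $H$. It asserts that $H\subseteq G$, that $U_e\in K_e$ for $e\in H$, and that $U_e>\theta_e$ for $e\in G\setminus H$.

A history is *$(t,\delta)$-balanced* if every $K_e$ lies in $[0,t+\delta]$ and every threshold is within $\delta$ of $t$. It is *reliable* if $\mathbb P[G\text{ is not typical}\mid\mathcal E]\le n^{-20}$.

**Lemma 4.1.** *Let $G$ be tame, fix $\tau<1$, and let $t\le\tau$. Let $\delta$ be at most a sufficiently small constant. Let $\mathcal E$ be reliable and let $e$ be open in $H$. Suppose that $\mathcal E$ is $(t,\delta)$-balanced, except possibly for the value of $\theta_e$. Then every interval $J\subseteq(\theta_e,1]$ with $|J|\ge1/n$ satisfies*
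$$\mathbb P[e\in G,\ U_e\in J\mid\mathcal E]=(1+O_\tau(\delta)+o(1))\,p\,|J|\exp(b^2t^2).$$

A *query* at an open pair $e$ asks whether $e\in G$ and $U_e\in(\theta_e,\theta_e+1/n]$. If so, $e$ joins $H$; otherwise $\theta_e$ increases by $1/n$. The *standard exposure* starts with $H=\emptyset$ and all thresholds zero. In each round, it goes through the pairs in a fixed order and queries those that are currently open in $H$. After $tn$ rounds it gives the *standard history at time $t$*, in which $H=\{e\in G:U_e\le t\}$.

**Lemma 4.2.** *Let $G,G'$ be tame with $\alpha=d/d'\le1/(1+\varepsilon)$, and fix $\eta\in(0,1)$. There is a random pair of histories $(\mathcal E,\mathcal E')$ such that sampling $G$ given $\mathcal E$ and $G'$ given $\mathcal E'$ produces the correct marginals, and w.v.h.p.:*

- *$\mathcal E$ is the standard history at time $1-\eta$;*
- *$\mathcal E'$ has the same exposed graph and is $(\alpha(1-\eta),o(1))$-balanced;*
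- *given $\mathcal E'$, the graph $G'$ is typical w.v.h.p.*

Lemmas 4.1 and 4.2 are proved in Section 5.

### 4.3 The last edges

Call a graph $F$ *$H$-compatible* if $F\cap H=\emptyset$ and $F\cup H$ is triangle-free.

**Lemma 4.3.** *Let $G$ be tame, and let $\mathcal E$ be a $(t,o(1))$-balanced history given which $G$ is typical w.v.h.p. Fix $s>0$ with $t+s$ bounded away from $1$ from below, and fix $0<c<\exp(-4b^2e^{b^2})$. Uniformly over families $\mathcal F$ of $H$-compatible graphs,*
$$\mathbb P[G\setminus H\in\langle\mathcal F\rangle\mid\mathcal E]\ge\mathbb P[G_{n,csp}\in\langle\mathcal F\rangle]-o(1).$$

**Lemma 4.4.** *Let $G$ be $T_{n,m}$ or $T_{n,d}$, and suppose it is tame. There is $C=C(b)$ such that the following holds for each fixed $\eta\in(0,1)$. A.a.s. the standard history at time $1-\eta$ is such that, conditional on it, $G\setminus H\preceq G_{n,C\eta p}$.*

Lemmas 4.3 and 4.4 are proved in Section 6.

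### 4.4 Completing the proof

*Proof of the 1-statement.* Both models are tame by Lemma 2.3. If $G=P_{n,m}$, apply Lemma 4.2 to $P_{n,(1+\varepsilon/2)m}$ and $G'$. For small $\eta$, the common exposed graph a.a.s. contains the first $m$ edges of the process, as required.

Otherwise, put $s=\varepsilon/(2+2\varepsilon)$. Take $c$ from Lemma 4.3 for $G'$ and $C$ from Lemma 4.4 for $G$, and choose $\eta$ with $C\eta\le cs$. Generate $(\mathcal E,\mathcal E')$ by Lemma 4.2, and condition on an outcome for which the conclusions of Lemmas 4.2 and 4.4 hold.

Given an increasing family $\mathcal U$, let $\mathcal F$ be the set of its $H$-compatible members. Since $G\setminus H$ is always $H$-compatible,
$$\mathbb P[G\setminus H\in\mathcal U\mid\mathcal E]\le\mathbb P[G_{n,C\eta p}\in\langle\mathcal F\rangle]+o(1)\le\mathbb P[G'\setminus H\in\mathcal U\mid\mathcal E']+o(1).$$
By (1), the conditional laws can be coupled so that a.a.s. $G\subseteq G'$. □

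*Proof of Corollary 1.5.* The first inequality is Lemma 4.3 for the trivial history, with $b=0$ and $c,s$ close to $1$. For the second, Theorem 1.3 gives $G\preceq P_{n,(1+\varepsilon/2)m}$. Run the process by offering the edges of $G_{n,(1+\varepsilon)p}$ first, in random order. The number rejected is at most the number of triangles, which is a.a.s. $o(m)$. Hence $P_{n,(1+\varepsilon/2)m}\preceq G_{n,(1+\varepsilon)p}$. □

*Proof of Corollary 1.6.* Use induction on $|F|$. For $e\in F$, take the history with $H=F-e$, all intervals $[0,1/n]$ and all thresholds zero. It has probability $n^{-O(1)}$, so it is reliable. As the labels are independent of the graph, Lemma 4.1 gives $\mathbb P[e\in G\mid H\subseteq G]\sim p$. □

## 5 Switching and coupling: proofs of Lemmas 4.1 and 4.2

### 5.1 Proof of Lemma 4.1

All probabilities are conditional on $\mathcal E$. Write $\approx$ for equality up to a factor $1+O(\delta)+o(1)$, and call the edges of $G\setminus H$ *hidden*. Apart from $e$, the hidden edges include all edges with label above $t+\delta$ and none with label below $t-\delta$.

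**Claim 5.1.** *Let $f=vw$ be open in $H$ and let $u\notin f$, where either $f=e$ or $u\in e$. Let $\phi(G)\in[0,1]$ depend only on $N(u)$ and $N(u)\cap N(v)$. For every interval $J'\subseteq(\theta_f,1]$,*
$$\mathbb E[\mathbf 1_{f\in G,\,U_f\in J'}\,\phi(G-f)]\approx\frac{p|J'|}{\kappa}\,\mathbb E[\mathbf 1_{f\text{ open in }G}\,\phi(G)]+O(n^{-18}).$$

*Proof.* Consider pairs of labelled graphs $G,G^*\in\mathcal E$ with
$$G^*=G-vy-wz+vw+yz.$$
We require that $v,w,y,z$ are distinct, that $y,z\notin N[u]$, and that $G\cup G^*$ is triangle-free. We also require that $U_f\in J'$ and that common edges have the same labels. Then $\phi(G^*-f)=\phi(G)$. The pairs $vy,wz,yz$ are open in $H$ and differ from $e$, so their labels range over intervals of length $\approx1-t$.

Given a typical $G$ in which $f$ is open, we must choose hidden edges $vy$ and $wz$ with $z\in O(y)$. Here $y$ is not adjacent to $w$. By (T1), (T2) and (T4), there are $\approx\kappa(1-t)^2d^2$ choices.

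Given a typical $G^*$ containing $f$, we must choose $y\in O(v)$ and a hidden edge $yz$ with $z\in O(w)$. Again $y$ is not adjacent to $w$. By (T1), (T3) and (T4), there are $\approx\kappa^2(1-t)nd$ choices.

Integrate $\rho(G)\phi(G)$ and $\rho(G^*)\phi(G^*-f)$ over all pairs, and divide by $\mathbb P[\mathcal E]$. By (T5), the integrands agree asymptotically unless both graphs are atypical. Atypical graphs contribute at most $n^2\cdot n^{-20}$ to their own integral. Therefore
$$|J'|(1-t)^3\kappa d^2\,\mathbb E[\mathbf 1_{f\text{ open}}\,\phi(G)]\approx(1-t)^3\kappa^2nd\,\mathbb E[\mathbf 1_{f\in G,\,U_f\in J'}\,\phi(G-f)]+O(n^{-18}).\quad◇$$

Now write $e=uv$ and $X=|N(u)\cap N(v)|$, and put $\pi_k=\mathbb P[X=k,\ e\notin G]$. The claim with $f=e$, $\phi=1$ and any third vertex gives
$$\mathbb P[e\in G,\ U_e\in J]\approx p|J|\pi_0/\kappa+O(n^{-18}),\tag{2}$$
and also $\mathbb P[e\in G]=O(p)$. It remains to find $\pi_0$.

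Let $a_{uw}$ be $1$ if $uw\in H$, $1/2$ if $uw$ is hidden, and $0$ otherwise. Since $e$ is open in $H$, every path $uwv$ has a hidden edge. Hence
$$X=\sum_w\big(a_{uw}\mathbf 1_{vw\text{ hidden}}+a_{vw}\mathbf 1_{uw\text{ hidden}}\big).$$
Apply Claim 5.1 with $f=vw$, $J'=(\theta_f,1]$ and $\phi=a_{uw}\mathbf 1_{X=k-1}$, and symmetrically with $u$ and $v$ exchanged. The sum $\sum_{w\in O(v)}a_{uw}$ vanishes if $e\in G$. If $e\notin G$ and $G$ is typical, it is $\approx\kappa d(1+t)/2$ by (T4). Thus, for $k\ge1$,
$$k\pi_k\approx pd(1-t^2)\,\pi_{k-1}+O(n^{-17}).$$
Since $\sum_k\pi_k=1-O(p)$, we obtain $\pi_0\approx\exp(-b^2(1-t^2))$. Substituting into (2) proves the lemma. □

### 5.2 Proof of Lemma 4.2

We run the standard exposure of $G$, producing its answers from queries to $G'$. When it reaches an open pair $e$, let $\pi$ and $\pi'$ be the probabilities that a query at $e$ succeeds in $G$ and in $G'$, given their current histories.

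1. If $\pi>\pi'$, stop.
2. Otherwise, with probability $\pi/\pi'$, query $e$ in $G'$.
3. Answer yes for $G$ exactly when this query is made and succeeds.

Given the whole past, the answer for $G$ is yes with probability $\pi$. The graph $G'$ is only queried adaptively. Hence both marginals are correct, and the two exposed graphs always agree.

In either model, the conditional probability of being atypical is a martingale with initial value $n^{-\omega(1)}$. By the maximal inequality, w.v.h.p. it stays $n^{-\omega(1)}$ throughout.

Let $\delta_j$ be the least $\delta$ such that, for all $i\le j$, the history of $G'$ after round $i$ is $(\alpha i/n,\delta)$-balanced. Let $b'=\lim d'/\sqrt n$, so that $\alpha b'=b+o(1)$. While $\delta_j$ is below a small constant, Lemma 4.1 shows that throughout round $j+1$,
$$\pi/\pi'=\alpha(1+O(\delta_j)+o(1))<1.$$

In $G'$, the threshold of an open pair is $1/n$ times the number of queries made at it. The same is true of the upper end of $K_e$ for an exposed edge $e$. By Azuma's inequality, w.v.h.p. each of these numbers stays within $n^{2/3}$ of the corresponding sum of the values $\pi/\pi'$. Hence
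$$\delta_j\le o(1)+O(1/n)\sum_{i<j}\delta_i.$$
Gronwall's inequality gives $\delta_j=o(1)$ for all $j\le(1-\eta)n$. In particular, w.v.h.p. the procedure does not stop early. □

## 6 The last edges: proofs of Lemmas 4.3 and 4.4

### 6.1 Proof of Lemma 4.3

Condition on $\mathcal E$. Let $I$ be the set of edges of $G\setminus H$ with label at most $t+s$, and put $\lambda=sp\exp(b^2(t+s)^2)$.

For a fixed pair $f$, revealing $I-f$ gives a history that is $(t+s,0)$-balanced except at $f$. By Markov's inequality, it is reliable w.v.h.p. So, outside a set of values $A$ of $I-f$ of total probability $n^{-\omega(1)}$, the graph $H\cup A$ has maximum degree at most $2d$, and Lemma 4.1 gives
$$\mathbb P[I=A+f]=(1+o(1))\lambda\,\mathbb P[I=A]\qquad\text{if $f$ is open in }H\cup A.\tag{3}$$

Put $q=csp$ and let $B\sim G_{n,q}$ be independent of $I$. List the pairs as $f_1,f_2,\dots$, and let $X_i$ agree with $I$ on the first $i$ pairs and with $B$ on the rest. Fix $i$ and put $f=f_i$. Let $\mathcal P$ be the event that $X_i+f\in\langle\mathcal F\rangle$ and $X_i-f\notin\langle\mathcal F\rangle$. Then
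$$\mathbb P[X_i\in\langle\mathcal F\rangle]-\mathbb P[X_{i-1}\in\langle\mathcal F\rangle]=\mathbb P[\mathcal P,\ f\in I]-q\,\mathbb P[\mathcal P].\tag{4}$$

Let $\pi_k$ be the probability that $\mathcal P$ holds, $f\notin I$, and the ends of $f$ have exactly $k$ common neighbours in $H\cup I$. By (3),
$$\mathbb P[\mathcal P,\ f\in I]=(1+o(1))\lambda\pi_0\pm n^{-\omega(1)}.$$

On $\mathcal P$, choose $F\in\mathcal F$ with $f\in F\subseteq X_i+f$. Since $H\cup F$ is triangle-free, each path of length two in $H\cup I$ between the ends of $f$ has an edge $g\in I\setminus F$. Deleting $g$ from $I$ preserves $\mathcal P$ and removes one common neighbour. In the other direction, there are at most $4d$ choices for $g$. Applying (3) to $g$ gives
$$k\pi_k\le(1+o(1))4d\lambda\,\pi_{k-1}+n^{-\omega(1)}.$$
Consequently $\mathbb P[\mathcal P]\le(\exp(4b^2e^{b^2})+o(1))\pi_0+n^{-\omega(1)}$. By the choice of $c$, the difference (4) is at least $-n^{-\omega(1)}$. Summing over $i$ proves the lemma. □

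### 6.2 Proof of Lemma 4.4

Put $r=\eta d$ if $d\le n^{1/4}$, and $r=d/\log^3n$ otherwise. In both cases $r\gg\log n$. By tameness and Chernoff's inequality, w.v.h.p. the following hold at all times $t\le1-r/d$ of the standard exposure.

- The edges with label above $t$ have all degrees between $(1-t)d/2$ and $2(1-t)d$.
- For all $u,v$, possibly equal, at least $\kappa^2(1-t)nd/2$ ordered pairs in $O(u)\times O(v)$ are such edges.

By the maximal inequality, w.v.h.p. these properties have conditional probability $1-n^{-\omega(1)}$ throughout the exposure.

Continue the exposure from time $1-\eta$ to time $1-r/d$. Use the switching of Claim 5.1 with $\phi=1$ and no restriction involving $u$. Its two counts are now $O((1-t)^2d^2)$ and $\Omega((1-t)nd)$, so each query succeeds with conditional probability $O(p/n)$. The constant does not depend on $\eta$. Hence the edges found in this stage embed in a copy of $G_{n,O(\eta p)}$ independent of the history at time $1-\eta$.

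Now let $H$ be the graph exposed at time $1-r/d$, and reveal the degrees $r_v\in[r/2,2r]$ of $R=G\setminus H$. Then $R$ is uniform among the $H$-compatible graphs with these degrees. For any $H$-compatible graph $R$, put
$$g(R)=\frac1{nr}\min_{u,v}e_R(O(u),O(v)),$$
where openness refers to $H\cup R$. Let $c=\kappa^2/8$. We may assume that $H\cup R$ has maximum degree at most $2d$ and that $g(R)\ge4c$ w.v.h.p. Changing one edge changes $g$ by $O(d/n)=o(1)$.

Put $\gamma=\min\{1-c/2,\,C_1d^3/n\}$ for a large absolute constant $C_1$. Let $L$ be least with $(\gamma+1/n)^L\le n^{-2}$. Then $L\le9$ if $d\le n^{1/4}$, and $L=O(\log n)$ always. The next claim therefore completes the proof.

**Claim 6.1.** *$R\preceq G_{n,O(rL^2/n)}$.*

*Proof.* We sample $R$ by a stationary Markov chain that replaces each old edge by a fresh random one.

**States.** Give each vertex $v$ a cyclically ordered set of $r_v$ slots, and fix a slot $s_0$ at a vertex $v_0$. A matching of slots is *valid* if it projects to a simple $H$-compatible graph. A uniform valid perfect matching projects to $R$.

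A *state* is a valid matching with $g\ge c$ that leaves exactly two slots unmatched: $s_0$ and one other, called the *head*. A state is *good* if $g\ge2c$. It is *closable* if the head lies at a vertex of $O(v_0)$.

Matching the head to $s_0$ injects the closable states into the valid perfect matchings, and the image contains all those with $g\ge4c$. It therefore suffices to generate a uniform closable state and close it.

Any state, with head at $x$ say, can be made into a valid perfect matching. Indeed, replace an edge $yz$ by $xy$ and $zv_0$, where $y\in O(x)$, $z\in O(v_0)$ and $y,z\notin\{x,v_0\}$. This map is at most $n^{O(1)}$-to-one, and it sends states that are not good to matchings with $g<4c$. Hence a uniform state is good w.v.h.p.

**Moves.** To *hit* a slot $s$ matched to $s'$, rematch $s$ to the head, so that $s'$ becomes the head. Do nothing if $s$ is unmatched or if the result is not a state. For fixed $s$, this is an involution on the states.

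Start from a uniform state. At step $i$, choose a uniform vertex $w_i$ and hit its next slot in cyclic order. Given $w_1,\dots,w_i$, the state at time $i$ is still uniform.

Let $z(y)$ be the vertex matched to the next slot of $y$. Call a time *fine* if the state is good and, for all $u,v$, at least $(1-\gamma)n$ vertices $y\in O(u)$ have $z(y)\in O(v)$.

Each time is fine w.v.h.p. To see this, first note that only $O(d^3)$ vertices $y$ can fail. Also, given the projected graph, the vertices $z(y)$ are independent uniform neighbours of the vertices $y$, with at most two exceptions. For a good state the expected number of suitable $y$ is therefore at least $cn-2$, and Chernoff's inequality applies.

Suppose that at a fine time the head is at $x$, and we choose $y\in O(x)$ with $z(y)\in O(v)$. Then the move succeeds and the pair $z(y)v$ remains open. So, from a fine time and for any $v$,
$$\mathbb P[\text{the next move succeeds and leaves the head in }O(v)]\ge1-\gamma.\tag{5}$$
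By stationarity, a uniform state is closable with probability at least $1-\gamma-o(1)$.

**All old pairs disappear.** Run the chain for $2T$ steps, where $T=4Lrn$. W.v.h.p. every slot is hit at least $L$ times by time $T$. A hit on a matched slot at $w$ succeeds if the state is good and the head is in $O(w)$.

Once a slot $s$ is next in turn at $w$, each step hits it with probability $1/n$. By (5), the conditional probability that all intervening times are fine and that its next hit finds the head outside $O(w)$ is at most
$$\frac1n+\sum_{j\ge0}\Big(1-\frac1n\Big)^j\frac\gamma n=\gamma+\frac1n.$$
Thus, with probability $1-O(r/n)$, every initial pair is broken by time $T$. From then on, every edge has the form $x_{i-1}w_i$, where $x_i$ is the vertex of the head at time $i$.

**No vertex is visited too often.** Split the run into $32L$ windows of $rn/4$ steps. W.v.h.p. no slot is hit twice within a window.

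A slot that stops being the head is matched to a slot that has just been hit. Within that window, it cannot become the head again until it is itself hit. So each slot becomes the head at most twice per window, and the head arrives at each vertex $O(rL)$ times. By (5), it moves from a fine time with probability at least $c/2$. Hence w.v.h.p. it spends $O(rL)$ steps at each vertex.

**The embedding.** Give each vertex an independent list of uniform random vertices, and read $w_i$ from the unused part of the list of $x_{i-1}$. This does not change the law of the chain.

Output the state at an independent uniform time $i^*\in(T,2T]$. This state is uniform. Given the run, w.v.h.p. every value of $x_{i^*}$ has probability $O(rL/T)=O(1/n)$. We may therefore sample $x_{i^*}$ by rejection from the list of $v_0$, w.v.h.p. using at most $r$ entries, and then sample $i^*$ given $x_{i^*}$.

Perform $L$ independent runs. A.a.s. some output is closable, and the first such output is a uniform closable state. After closing it, a.a.s. each edge joins a vertex to one of the first $k=O(rL^2)$ entries of its list.

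Finally, join each vertex to an initial segment of its list, of independent $\operatorname{Poisson}(2k)$ length. The resulting simple graph is $G_{n,q}$ with $q=1-e^{-4k/n}$, and w.v.h.p. all segments have length at least $k$. ◇ □

## 7 Global structure: proof of Lemma 2.2

We use Scott's regularity lemma [20]. For each $\delta>0$, every sufficiently large graph of density $(1+o(1))p$ has a partition $V_0,\dots,V_k$ as follows. We have $1/\delta\le k=O_\delta(1)$ and $|V_0|\le\delta n$, and the other parts have equal size. All but $\delta k^2$ pairs of these parts are *regular*: any subsets of relative size at least $\delta$ span density within $\delta p$ of the density of the pair.

Choose constants $\varepsilon\gg\alpha\gg1/K_0\gg\zeta\gg\delta$, put $K=K_0^3$, and partition $G$. For $x\in\{K_0,K\}$, let $D_x$ consist of the vertex pairs that meet $V_0$, lie inside a part, or lie in a pair of parts that is irregular or has density above $xp$. Then $D_x$ contains at most a $2/x$ fraction of all pairs.

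There are $e^{O(n)}$ choices for $D_{K_0}$. So the number of graphs with more than $\alpha m$ edges in $D_{K_0}$ is at most $e^{O(n)}2^m(2/K_0)^{\alpha m}\nu\le\nu e^{-b^2m}$. Discard these graphs.

Let $G_0=G\setminus D_K$, and let $pW$ be the step function of its densities. Define $W_G$ by taking $\min\{W,K_0\}$ outside $D_K$ and $1$ on $D_K$, and then normalizing. The normalizing factor is $1+O(\alpha)$. Properties (a) and (b) follow. Moreover, these changes before normalizing do not increase $\operatorname{Ent}$, and they increase $t_\triangle$ by $O(K_0^2/K)$. Hence
$$\Phi_b(W_G)\le(1+O(\alpha))\Phi_b(W)+O(\alpha).\tag{6}$$

For (c), fix the partition, $W$, and the numbers $d_{u,i}=|N_{G_0}(u)\cap V_i|$. There are $e^{o(m)}$ choices. Build $G_0$ one part at a time. For $u\in V_j$, list its neighbours in $V_1$, then those in $V_2$, and so on up to $V_{j-1}$. Call $u$ *low* if this list has length at most $2Kd$. By regularity, all but a $\delta$ fraction of each part is low.

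Let $u$ be low. For $i<j$, let $A_i$ be the set of vertices of $V_i$ with no neighbour listed so far. A choice $w\in V_l$ with $l<i$ is *exceptional for $i$* if
$$|A_i|\ge\delta|V_i|\quad\text{and}\quad|N(w)\cap A_i|<(W_{li}-\delta)p|A_i|.$$
At most $\delta|V_l|$ choices are exceptional for $i$. So the proportion of lists with more than $\zeta d$ exceptional choices for some $i$ is at most $k2^{2Kd}\delta^{\zeta d}$. For any other list, when we reach $V_i$ we have
$$|A_i|\le|V_i|\exp\Big(\alpha-\sum_{l<i}pW_{li}d_{u,l}\Big).$$
The neighbours of $u$ in $V_i$ must lie in $A_i$. Therefore the proportion of lists that create no triangle is at most
$$2\exp\Big(\alpha\sum_{i<j}d_{u,i}-\sum_{l<i<j}pW_{li}d_{u,l}d_{u,i}\Big).$$
The factor $2$ absorbs the exceptional lists, since the exponent is $O(K^3d)$ in absolute value and $\delta$ is small.

For each $l<i<j$, all but a $3\delta$ fraction of the vertices $u\in V_j$ are low and have $d_{u,h}\ge(W_{hj}-\delta)p|V_h|$ for $h=l,i$. So the last sum, added over all low $u$, is at least $(b^2t_\triangle(W)/3-\alpha)m$.

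Put $e_{ij}=pW_{ij}|V_i||V_j|$. By the multinomial theorem, the product of $|V_i|^{d_{u,i}}/d_{u,i}!$ over $u\in V_j$ is at most $(e/(pW_{ij}))^{e_{ij}}$. It follows that
$$\sum_{G_0}p^{|G_0|}\le\exp\big((1-\Phi_b(W)+3\alpha)m\big).$$
The deleted edges contribute a factor $\sum_{|E|\le\alpha m}p^{|E|}\le\exp(O(\alpha\log(1/\alpha))m)$. Since $p^m\nu=e^{m+o(m)}$, property (c) now follows from (6). □

## 8 Local structure: proof of Lemma 2.3

### 8.1 The process

Let $G_i$ be the graph after $i$ steps, and put $t=i/m$ and $a=e^{-b^2t^2}$. Let $Q$ be the number of open pairs. For $u\ne v$, let $Y_{uv}$ be the set of $w\in N(v)\setminus\{u\}$ such that $uw$ is open in $G_i-v$. Let $Y_{uv}^j$ be its subset with $vw\in G_j$. We track the following variables.

| Variable | Trajectory | $m\times$ expected change |
|---|---|---|
| $\deg(v)/d$ | $t$ | $1$ |
| $\lvert O(u)\rvert/n$ | $a$ | $-2b^2ta$ |
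| $\lvert O(u)\cap O(v)\rvert/n$ | $a^2$ | $-4b^2ta^2$ |
| $\lvert Y^j_{uv}\rvert/d$ | $a\min\{t,j/m\}$ | $a\mathbf 1_{i<j}-2b^2ta\min\{t,j/m\}$ |

Let $D_i$ be the largest deviation from a trajectory up to step $i$. Stop if $D_i>\kappa/2$ or if some codegree exceeds $K=\sqrt{d/\log n}$. Before stopping, $Q=\Omega(n^2)$, so any $k$ given pairs are all selected with probability at most $(O(p))^k$. The codegree condition therefore stops us with probability at most $n^2(O(d^2/(nK)))^K=n^{-\omega(1)}$.

The last column is correct up to $O(D_i)+o(1)$, for the following reasons.

- Each open pair is selected with probability $(1+O(D_i))p/(am)$.
- A non-adjacent pair $uw$ gains a common neighbour through exactly $|Y_{uw}|+|Y_{wu}|$ open pairs. This happens with probability $(2b^2t+O(D_i)+o(1))/m$.
- Only $O(K)$ selections destroy both of two open pairs $uw$ and $vw$.
- The set $Y^j_{uv}$ gains an element exactly when $i<j$ and the selected pair is $vw$ with $w\in O(u)\cap O(v)$.

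Each variable has increments $O(K/d+d/n)=o(1/\log n)$ and expected absolute increments $O(1/m)$. By Freedman's inequality, w.v.h.p. all the martingale errors are $o(1)$. Gronwall's inequality then gives $D_m=o(1)$. Since w.v.h.p. the $i$th label is $i/m+o(1)$ for all $i$, we obtain (T1)–(T4).

For (T5), note that $\rho(G)=m!\prod_{i<m}Q(G_i)^{-1}$. The graph $G_i^*$ arises from $G_i$ by exchanging at most two edges for equally many others. Adding or deleting $uv$ changes $Q$ by $|Y_{uv}|+|Y_{vu}|+O(1)$, and changing another pair alters this quantity by $O(K)$. So each deletion increases $Q$ by $2tad+o(d)$, and each addition decreases it by $2tad+o(d)$. Thus $Q(G_i^*)=Q(G_i)+o(d)$, and $\rho(G^*)/\rho(G)=\exp(o(md/n^2))=1+o(1)$.

The graph of open pairs has degrees $an+o(n)$ and codegrees $a^2n+o(n)$. By the Cauchy–Schwarz inequality, it has $a|A||B|+o(n^2)$ ordered pairs in every $A\times B$. Azuma's inequality and a union bound over $A,B$ show that $P_{n,m}$ is quasirandom w.v.h.p.

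Finally, each typical run has probability $\binom n2^{-m}e^{b^2m/3+o(m)}$, and each graph arises from $m!$ runs. Hence
$$|\mathcal T_{n,m}|\ge\nu e^{-b^2m/3-o(m)}.\tag{7}$$

### 8.2 A reduction for the uniform models

Property (T5) is trivial for the uniform models. For the other properties, it suffices to prove that w.v.h.p., for all $u\ne v$ and all $A$,
$$\begin{gathered}\deg(u)=d+o(d),\qquad e(A,O(u))=\kappa d|A|+o(m),\\ |O(u)|=\kappa n+o(n),\qquad|O(u)\cap O(v)|=\kappa^2n+o(n).\end{gathered}\tag{8}$$

To see this, fix $u\ne v$. Consider switchings $G^*=G-vx-yz+vy+xz$ on four distinct vertices, with $G\cup G^*$ triangle-free. Thus $x\in N(v)$, $y\in O(v)$, $z\in O(x)$ and $yz\in G$. The reverse of a switching has the same form.

Let $X=|N(u)\cap N(v)|$. Under (8), there are $(\kappa^2+o(1))Xnd$ switchings with $x\in N(u)$ and $y\notin N[u]$. Each lowers $X$ by one, and there are $O(d^3)$ reverse switchings. So
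$$k\,\mathbb P[X=k]\le O(1)\,\mathbb P[X=k-1]+n^{-\omega(1)},$$
which gives (T2).

Next restrict to $uv\notin G$, and let $Y=|N(v)\cap O(u)|$. Switchings with $x,y,z\notin N[u]$ leave $O(u)$ unchanged. By (8) and (T2), the numbers of these that lower and raise $Y$ are, respectively,
$$Y\kappa^2(1-\kappa)nd+o(nd^2)\qquad\text{and}\qquad(d-Y)\kappa^3nd+o(nd^2).$$
Their difference is $\kappa^2nd(Y-\kappa d)+o(nd^2)$. For fixed $\xi>0$, the law of $Y$ therefore decays geometrically outside $\kappa d\pm\xi d$, up to errors $n^{-\omega(1)}$. So $Y=\kappa d+o(d)$ w.v.h.p. Chernoff's inequality for the labels now gives (T1) and (T4).

### 8.3 The model $T_{n,m}$

If $0<b<b_*$, then the definition of $b_*$ and Pinsker's inequality give
$$\Phi_b(W)-b^2/3\ge(1-b^2/b_*^2)\operatorname{Ent}(W)\ge\tfrac12(1-b^2/b_*^2)\|W-1\|_1^2.$$
By Lemma 2.2 and (7), for every fixed $\delta>0$,
$$\mathbb P\Big[\max_{A,B}\big|e(A,B)-p|A||B|\big|>\delta m\Big]\le e^{-\Omega(m)}.\tag{9}$$
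For $b=0$, (9) follows from (7) and Chernoff's inequality in $G_{n,m}$. So $T_{n,m}$ is quasirandom w.v.h.p.

**Claim 8.1.** *Let $\Gamma$ be a quasirandom graph on $V$, let $A\subseteq V$, and let $k=O(d)$. For a sequence $w_1,\dots,w_k\in V$, let $A_i$ be the set of vertices of $A$ with no neighbour among $w_1,\dots,w_i$.*

*(a) If $\Delta(\Gamma)=O(d)$, then all but $e^{-\omega(d)}n^k$ sequences have $|A_i|=|A|e^{-pi}+o(n)$ for all $i$.*

*(b) If $|V|=n-o(n)$, then the number $I_k$ of independent $k$-sets is at least $\frac{n^k}{k!}e^{-pk^2/2+o(d)}$. If also $\Delta(\Gamma)=O(d)$, then equality holds.*

*Proof.* By quasirandomness, there is $\gamma=o(1)$ such that, at each step, all but $\gamma n$ choices of $w_i$ have $|N(w_i)\cap A_{i-1}|=p|A_{i-1}|\pm\gamma d$. Call the other choices exceptional, and put $\zeta=(\log(1/\gamma))^{-1/2}$.

At most $2^k\gamma^{\zeta d}n^k=e^{-\omega(d)}n^k$ sequences have more than $\zeta d$ exceptional steps. For the others, the accumulated error is $O((\gamma+\zeta)d^2)=o(n)$. This proves (a).

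For (b), take $A=V$. A sequence lists an independent set exactly when each $w_i$ is a new vertex of $A_{i-1}$. Sequences with no exceptional step give the lower bound, and (a) gives the upper bound. ◇

Condition on $uv\notin G$ and on a quasirandom graph $\Gamma=G-u-v$. The degrees $k,l$ of $u,v$ have a fixed sum, and their law is proportional to $I_kI_l$.

Put $j=\lceil d\rceil$. We have $I_k\binom kj\le I_{k-j}\binom nj$. For $l\le2d$, Claim 8.1(b) gives $I_l\binom nj\le e^{O(d)}I_{l+j}$. Hence, if $l\le 2d$ and $k\ge Cd$ for a large constant $C$,
$$I_kI_l\le e^{O(d)}\binom kj^{-1}I_{k-j}I_{l+j}\le e^{-d}I_{k-j}I_{l+j}.$$
In a quasirandom triangle-free graph, every neighbourhood is independent and so has size $o(n)$. Every vertex thus has a non-neighbour of degree at most $2d$. It follows that $\Delta(G)\le Cd$ w.v.h.p.

The equality in Claim 8.1(b) now applies. For fixed $\xi>0$, a difference $|k-l|\ge\xi d$ has probability $e^{-\Omega(d)}$, by comparison with the balanced split. Any two vertices have a common non-neighbour, so w.v.h.p. all degrees are $d+o(d)$.

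Finally, given $G-u$, the set $N(u)$ is a uniform independent set of a prescribed size. Apply Claim 8.1 in $G-u$, first with $A=V$ and then with $A=O_{G-u}(v)$. W.v.h.p., $|O(u)|=\kappa n+o(n)$ and $|O(u)\cap O(v)|=\kappa|O(v)|+o(n)$. Together with quasirandomness, this proves (8).

### 8.4 The model $T_{n,d}$

If $b=0$, then every $d$-regular graph satisfies (8). So assume $0<b<b_*$. Fix $\xi\in(0,\kappa^2/2)$, and let $\eta$ be a sufficiently small constant in terms of $\xi$ and $b$.

Let $\Gamma$ be a quasirandom triangle-free graph on $[n]$ with $\Delta(\Gamma)\le d$ and $m-M$ edges, where $M=o(m)$. Let $S$ be its set of isolated vertices. Call $\Gamma$ *repairable* if every $u\notin S$ has degree at least $(1-\eta)d$ and $|O(u)|\ge\kappa n/2$. A *repair* of $\Gamma$ is a member of $\mathcal T_{n,d}$ that differs from $\Gamma$ in $O(M)$ edges, and in $O(\eta d)$ edges at each vertex outside $S$.

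**Claim 8.2.** *There is $C=C(b)$ such that every family $\mathcal D$ of repairable graphs with a common degree sequence has at least $|\mathcal D|(Cp)^{-M}$ distinct repairs.*

*Proof.* List each vertex $u$ consecutively $d-\deg(u)$ times, and process the list two entries $u,v$ at a time. Choose a surviving edge $yz$ of $\Gamma$ with $y\in O(u)$, $z\in O(v)$ and $y,z\notin\{u,v\}$. Replace it by $uy$ and $vz$. This creates no triangle, even if $u=v$.

We impose two restrictions. No vertex serves as $y$ or $z$ more than $\eta d$ times. If $u\in S$, we require $|N(y)\cap O(u)|\le2p|O(u)|$, and likewise for $v$ and $z$.

For $u\notin S$, the set $O(u)$ loses $O(\eta d^2)\le\kappa n/4$ vertices in total. A vertex $u\in S$ stays isolated until its turn, and during its turn $|O(u)|\ge(1-4p)^dn-O(d)$. Thus $O(u)$ and $O(v)$ always have linear size.

The graph stays quasirandom, so the restrictions exclude only $o(n)$ vertices. Each of the $M$ steps therefore has $\Omega(nd)$ choices. Given the list, each step can be undone in at most $d^2$ ways. Double counting proves the claim. ◇

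From a typical quasirandom member of $\mathcal T_{n,m}$, delete the edges with labels in $[1-\zeta,1]$, where $\zeta\to0$ slowly. This leaves a repairable graph. There are $e^{o(m)}$ degree sequences, and the sum of $(Cp)^{|E|}$ over sets $E$ of $o(m)$ pairs is $e^{o(m)}$. So Claim 8.2 gives
$$|\mathcal T_{n,d}|\ge e^{-o(m)}|\mathcal T_{n,m}|.\tag{10}$$
By (9), $T_{n,d}$ is quasirandom w.v.h.p.

Call a set $Z$ of one or two vertices *bad* if $|\bigcap_{u\in Z}O(u)|$ differs from $\kappa^{|Z|}n$ by more than $\xi n$. To prove (8), it remains to show that w.v.h.p. there is no bad set.

Let $S$ be a set of $s\le\eta n$ vertices. Let $\Gamma$ be a quasirandom graph on $[n]\setminus S$ with $\Delta(\Gamma)\le d$. Consider sets $E$ of edges meeting $S$ in which every vertex of $S$ has degree $d$. Call $E$ *dense* if more than $\eta sd/2$ of its edges lie inside $S$. Call $E$ *unusual for $\Gamma$* if there are at least $s/8$ disjoint sets $Z\subseteq S$, each of size one or two, such that:

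- each vertex of $Z$ has at most $8\eta d$ neighbours in $S$;
- the number of vertices of $\Gamma$ with no $\Gamma$-neighbour in $N_E(Z)$ differs from $\kappa^{|Z|}n$ by more than $\xi n/2$.

**Claim 8.3.** *The sum of $p^{|E|}$ over unusual $E$ is $e^{-\omega(sd)}$. If $s=o(n)$, the same holds for dense $E$.*

*Proof.* The possible edge sets inside $S$ have total weight at most $e^{sd}$. The possible outside neighbourhoods of one vertex have total weight at most $e^d$.

For a set $Z$ as above, concatenate the outside neighbourhoods of its vertices, each in any order. The resulting sequence has length $(1-O(\eta))|Z|d$, so it is one of the exceptions in Claim 8.1(a). These neighbourhoods thus have total weight $e^{-\omega(d)}$. There are $n^{O(s)}$ choices for the sets $Z$, which proves the first assertion.

Dense sets have total weight at most
$$e^{sd}\sum_{f>\eta sd/2}\frac{(ps^2)^f}{f!}\le e^{2sd}(s/n)^{\eta sd/2}.\qquad◇$$

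We use the following observation twice. Suppose that $G\in\mathcal T_{n,d}$ is quasirandom and that at least half of $S$ is covered by disjoint bad sets. Let $E$ be the set of edges meeting $S$. If $E$ is not dense, then at most $s/8$ vertices of $S$ have more than $8\eta d$ neighbours in $S$. At least $s/8$ of the bad sets avoid these vertices. For such a set $Z$, the count in the definition of unusual differs from $|\bigcap_{u\in Z}O(u)|$ by $O(\eta n)$. Hence $E$ is unusual for $G-S$. This remains true if $O(\eta d)$ edges are changed at each vertex of $G-S$.

Take a maximal family of disjoint bad sets, and let $B$ be its union. We first show that $|B|=o(n)$ w.v.h.p. Fix $\zeta\in(0,\eta/4)$, and suppose that $S$ is a union of $\zeta n$ disjoint bad sets. By quasirandomness $E$ is not dense, so it is unusual for $G-S$. By Claim 8.3, the number of such graphs $G$ is at most
$$p^{-m}\,2^n(1+p)^{\binom n2}e^{-\omega(m)}=\nu e^{-\omega(m)}.$$
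This is negligible by (7) and (10).

Now suppose that $B\ne\emptyset$ and $|B|=o(n)$. Enlarge $B$ to a set $S$ by repeatedly adding a vertex with more than $\eta d$ neighbours in the current set. Every intermediate set $S'$ spans at least $\eta d(|S'|-|B|)$ edges, so quasirandomness forces $s=|S|=o(n)$.

Let $E$ be the set of edges meeting $S$. No vertex outside $S$ is bad, so $G-E$ is repairable. If $s>2|B|$, then $E$ is dense. Otherwise, the observation shows that $E$ is dense, or is unusual for $G^*-S$ for every repair $G^*$ of $G-E$.

Apply Claim 8.2 for each $(S,E)$, and then apply Claim 8.3 for each $(S,G^*)$. The number of graphs $G$ under consideration is at most
$$|\mathcal T_{n,d}|\sum_{s\ge1}n^sC^{sd}e^{-\omega(sd)}=n^{-\omega(1)}|\mathcal T_{n,d}|.$$
This proves (8) and completes the proof of Lemma 2.3. □
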